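\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\newcommand{\negl}{\mathsf{neg}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\avg}[1]{\langle #1\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
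\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Multiple self-similar solutions to critical SQG]{Arbitrarily many self-similar solutions to the critical surface quasi-geostrophic equations from one initial datum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that self-similar solutions of the unforced critical surface quasi-geostrophic equations are not determined by their initial data. For every $n$, we find a $0$-homogeneous function, smooth away from the origin, all of whose large multiples generate at least $2n+1$ bounded, smooth, exactly self-similar solutions. The multiplicity survives perturbation of the datum, and a bifurcation occurs as the amplitude increases. This establishes, for critical SQG, the steady form of the non-uniqueness scenario of Jia and \v{S}ver\'ak, whose study in this setting was begun by Albritton and Bradshaw. The solutions are distinguished by the size of an eddy at a hyperbolic stagnation point. The proof combines \emph{a priori} flux estimates with the fixed point index and uses neither spectral information nor a computer.
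\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A scale-invariant evolution problem loses uniqueness as soon as the steady problem for its self-similar profiles does. For the Navier-Stokes equations, Jia and \v{S}ver\'ak~\cite{JS1,JS2} constructed self-similar solutions of arbitrary size and conjectured that they bifurcate as the datum grows. Guillod and \v{S}ver\'ak~\cite{GS} then computed several profiles with a common datum.

Albritton and Bradshaw~\cite{AB} carried this program over to the \emph{critical surface quasi-geostrophic equations}
\begin{equation}\label{eq:sqg}\tag{SQG}
\p_t\theta+\vec R^\perp\theta\cdot\nabla\theta+\Lambda\theta=0\quad\text{on }\R^2\times\R_+ .
\end{equation}
Here $\Lambda=(-\Delta)^{1/2}$, $\vec R^\perp=\nabla^\perp\Lambda^{-1}$, and $\nabla^\perp=(-\p_2,\p_1)$. Smooth solutions of~\eqref{eq:sqg} exist globally~\cite{CV,KNV}. Scale-invariant data, however, are $0$-homogeneous and hence discontinuous at the origin. It is shown in~\cite{AB} that every bounded $0$-homogeneous datum with a rotational symmetry generates a self-similar solution, and that the solution is unique if the datum is small in the Lipschitz norm on the circle. Whether it stays unique at large amplitude was left open. We show that it does not.

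\subsection{Main results}

\subsubsection*{Symmetries} We call a function on $\R^2$ \emph{odd} if it is odd in each variable separately. This is the class of~\cite{AB} whose symmetry group is generated by the rotation through $\pi$ and a reflection. For bounded odd $\theta$, the free constant in $\vec R^\perp\theta$ is fixed by requiring the velocity to change sign under $x\mapsto-x$.

By a \emph{self-similar solution} we mean a bounded smooth solution of~\eqref{eq:sqg} of the form $\theta(x,t)=\vartheta(x/t)$ which attains its initial datum weakly-$*$ in $L^\infty$. We call $\vartheta$ its profile.

\begin{theorem}[Multiple self-similar solutions]\label{thm:main}
Let $n\geq1$. There exist an odd $0$-homogeneous function $\theta_0\in C^\infty(\R^2\setminus\{0\})$ and $A_0>0$ with the following properties.

(Multiplicity) For every $A\geq A_0$, there are at least $2n+1$ distinct odd self-similar solutions with initial datum $A\theta_0$.

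(Persistence) For every $A\geq A_0$, the same holds for all odd $0$-homogeneous data in an $L^\infty$ neighborhood of $A\theta_0$.

(Bifurcation) There exist $A_*\in(0,A_0]$ and $A_k\to A_*$ such that each $A_k\theta_0$ generates two distinct odd self-similar solutions, and both sequences of profiles converge locally uniformly to one profile with datum $A_*\theta_0$.
\end{theorem}

In particular, the uniqueness hypothesis in the conditional stability theorem \cite[Theorem~1.3]{AB} can fail, and so can the conclusion of that theorem.

\begin{remark}
In~\cite[Remark~1.4]{AB} it is suggested that uniqueness might be lost through the breaking of a reflection symmetry, while surviving among reflection-symmetric solutions. Our mechanism is different: every solution in Theorem~\ref{thm:main} keeps both reflections. We do not prove that symmetry breaking also occurs, and we do not treat $m$-fold symmetry for $m\geq3$. The datum is explicit up to the choice of a small parameter, but the resulting $A_0$ is extremely large.
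\end{remark}

\subsection{Comparison with existing literature}

\subsubsection*{SQG theory} Small self-similar solutions were found by Marchand and Lemari\'e-Rieusset~\cite{ML}, and large ones in~\cite{AB}. Buckmaster, Shkoller and Vicol~\cite{BSV} obtained non-uniqueness by convex integration, in a class where $\theta$ has negative regularity. Mengual and Solera~\cite{MS}, following Vishik~\cite{V}, proved that Leray solutions of the \emph{forced} equation are not unique. Yuzbasioglu~\cite{Y} showed that Leray solutions are unique for generic data. We know of no earlier example of two self-similar solutions of~\eqref{eq:sqg} with the same datum.

\subsubsection*{Navier-Stokes theory} Non-uniqueness caused by an unstable self-similar solution was proved with a force by Albritton, Bru\'e and Colombo~\cite{ABC}. A computer-assisted proof without force is given by Hou, Wang and Yang~\cite{HWY}. Constructions based on cascades appear in~\cite{CP,HQSZ}. These works do not exhibit two self-similar profiles with a common datum. Such profiles are observed numerically in~\cite{GS} and, in the plane, in~\cite{AGKR}. The existence of large planar profiles is proved in~\cite{AGKR,GLX}.

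\subsubsection*{Miscellaneous} Our background flow is an SQG version of the Bahouri-Chemin flow~\cite{BC}, and its strain is extracted from the Biot-Savart law as in Kiselev and \v{S}ver\'ak~\cite{KS}. The use of first moments in a quadrant, where only the images contribute, goes back to Iftimie, Sideris and Gamblin~\cite{ISG}. Eddies on which the transported scalar is constant are familiar from the Prandtl-Batchelor theory~\cite{Ba}, and flows with and without an eddy coexist in Gol'dshtik's model of separation~\cite{Go}. The idea that one homogeneous datum may roll up in different ways appears for the Euler equations in~\cite{BM}. The final count follows the pattern of Amann's three-solutions theorem~\cite{Am}.

\subsection{Strategy of the proof}

This subsection is heuristic. Write $\theta(x,t)=A\Theta(y)$ with $y=x/(At)$, and put $\nu=1/A$. The profile equation is
\begin{equation}\label{eq:profile}
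V\cdot\nabla\Theta+\nu\Lambda\Theta=0,\qquad V=\nabla^\perp\psi-y,\qquad\psi=\Lambda^{-1}\Theta .
\end{equation}
Fluid arrives from infinity, labelled by its polar angle $\varphi$ and carrying the value $\theta_0(\varphi)$. Since $\div V=-2$, a region of area $m$ absorbs a flux $2m$. By oddness, the coordinate axes act as walls.

\subsubsection*{The outer flow} We take $\theta_0=1$ on most of the first quadrant and $\theta_0\approx0$ for $\varphi<\e$. The fluid then runs in along the $y_1$-axis and out along the $y_2$-axis. Near the corner $\psi\approx Sy_1y_2$, with a strong strain $S\approx1/\e$.

\subsubsection*{Corner eddies} Inside the wedge $\varphi<\e$ we put a thin band with a negative value $-a$, separated from the wall by a much thinner layer with value $0$. There are two consistent outcomes. In the first, the band sweeps past the corner too quickly to accumulate. In the second, the corner holds an eddy of size $a/S$ with value $-a$. The eddy absorbs the fluid closest to the wall. It is large enough to swallow the whole separating layer, so it feeds mainly on the band, and this sustains it. A staircase of $n$ bands gives $n+1$ outcomes.

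\subsubsection*{Counting solutions} We neither construct these flows nor linearize around them, and we have almost no information far downstream. Instead we prove \emph{gaps}: certain integrals of $\Theta$ near the corner avoid certain values, for every solution. Each outcome then has fixed point index $1$. Since the total index is $1$, there are $n$ further solutions.

\section{Linear theory}

Let $Q=(0,\infty)^2$ and $Q_r=Q\cap B_r$. The two half-axes bounding $Q$ are the \emph{walls}. We write $d=\min(y_1,y_2)$, and $\varphi\in(0,\pi/2)$ is the polar angle. Functions on $Q$ are identified with their odd extensions. Integrals are over $Q$ unless indicated otherwise.

\subsection{Non-local operators}

Let $\bar z=(z_1,-z_2)$. On bounded odd functions, $\Lambda^{-1}$ is the operator $Gu(y)=\int G(y,z)u(z)\,dz$ with
\begin{equation}\label{eq:G}
\begin{aligned}
G(y,z)&=\frac1{2\pi}\Big(\frac1{|y-z|}-\frac1{|y-\bar z|}-\frac1{|y+\bar z|}+\frac1{|y+z|}\Big)\\
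&=\frac6\pi\,y_1y_2z_1z_2\int_0^1\!\!\int_0^1\big(|y-z|^2+4py_1z_1+4qy_2z_2\big)^{-5/2}\,dp\,dq .
\end{aligned}
\end{equation}
We use the weighted average $\avg{u}_r=\int_{Q_r}u\,y_1y_2\big/\int_{Q_r}y_1y_2$.

\begin{lemma}[The Green function]\label{lem:G}
Let $|u|\leq1$ and $r>0$.
\begin{enumerate}
\item[(i)] $0\leq G(y,z)\les\min(|y-z|^{-1},\,y_iz_i|y-z|^{-3})$ for $i=1,2$, and $\Delta_yG\geq0$ for $y\neq z$. Moreover, $\norm{Gu}_{L^\infty}\les\norm{u}_{L^1}^{1/2}$.
\item[(ii)] If $u\geq0$, then $Gu\ges\avg{u}_r\,y_1y_2/r$ on $Q_{2r}$.
\item[(iii)] $\p_1G1=\frac2\pi\arsinh(y_2/y_1)$, $\p_2G1=\frac2\pi\arsinh(y_1/y_2)$, and $|Gu|\les d\log(2|y|/d)$.
\item[(iv)] If $u=0$ on $Q_r$, then $Gu=y_1y_2k(y)$ on $Q_{r/2}$, where $|k|\les r^{-1}$, $|\nabla k|\les r^{-2}$, and $k(0)=\frac6\pi\int u\,z_1z_2|z|^{-5}\,dz$.
\item[(v)] $\int_{Q_r}e^{c|\nabla Gu|}\les r^2$, and $\norm{\nabla Gu}_{L^p}\leq Cp\norm{u}_{L^p}$ for $2\leq p<\infty$.
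\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $G$ is at most the corresponding kernel of either half-plane. Its Laplacian is the alternating sum in~\eqref{eq:G} with exponent $-3$, which is non-negative because $t^{-3/2}$ is convex. This gives (i). Items (ii) and (iv) are read off from the second line of~\eqref{eq:G}. For (iii), differentiate $\operatorname{sgn}(y_1y_2)$, and use $|Gu|\leq G1=y\cdot\nabla G1$. Finally, $\nabla Gu=\vec Ru$ is bounded in $\mathrm{BMO}$ and has mean zero on $B_r$. So (v) consists of the John-Nirenberg inequality and the usual $L^p$ bound for the Riesz transforms.
\end{proof}

We split $\p_1G=D_1+J_1$. The operator $D_1$ comes from the first two terms in~\eqref{eq:G}. Its kernel is antisymmetric in $(y,z)$ and is $O(|y-z|^{-2})$. The operator $J_1$ comes from the images across the $y_2$-axis, and its kernel is
\[
J_1(y,z)=\frac{y_1+z_1}{2\pi}\Big(\frac1{|y+\bar z|^3}-\frac1{|y+z|^3}\Big)\geq0 .
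\]
Exchanging the coordinates gives $\p_2G=D_2+J_2$. The factors $1/2$ below are essential.

\begin{lemma}[Velocity induced by the images]\label{lem:images}
Let $0\leq u\leq1$.
\begin{enumerate}
\item[(i)] $J_iu\leq\frac12\p_iG1$ for $i=1,2$.
\item[(ii)] Suppose that $u$ has compact support in $Q$, so that $Gu/(y_1y_2)$ is continuous on $\overline Q$. If $Gu/(y_1y_2)\leq\mu$ on the walls, then $J_1u\leq\frac12\mu y_2$ and $J_2u\leq\frac12\mu y_1$ on $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating first in $z_1$ gives $J_11=\frac1\pi\arsinh(y_2/y_1)$, which proves (i). For (ii), define $H(y,y_3)$ like $J_1u(y)$, but with $y_3^2$ added to both squared distances. Then $H$ is harmonic in $Q\times\R$, tends to zero at infinity, and vanishes for $y_2=0$. By convexity of $t^{-3/2}$, it decreases in $|y_3|$. On $\{y_1=0\}$ the kernels of $D_1$ and $J_1$ coincide, so there $H\leq J_1u=\frac12\p_1Gu\leq\frac12\mu y_2$. The maximum principle gives $H\leq\frac12\mu y_2$ everywhere. The bound for $J_2$ is symmetric.
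\end{proof}

\subsection{Drift-diffusion and tracers}

We quote the following from~\cite[Lemmas~2.6--2.8]{AB}. It rests on~\cite{CV}.

\begin{lemma}[Bounded solutions]\label{lem:AB}
For $B>0$ there are $\kappa\in(0,1)$ and $C_B>0$ with the following property. Let $v$ be divergence free on $\R^2\times(0,1)$, with
\[
\norm{v}_{L^\infty_t\mathrm{BMO}_x}\leq B,\qquad\sup_t t^\kappa[v]_{C^\kappa}<\infty,\qquad\sup_t\sup_{R\geq1}R^{-2}\int_{B_R}|v|^3<\infty .
\]
For each bounded datum $g$, the equation $\p_t\theta+v\cdot\nabla\theta+\Lambda\theta=0$ has a unique bounded solution which is bounded in $C^{1,\kappa}(\R^2)$ locally in $t\in(0,1]$ and attains $g$ weakly-$*$. It satisfies $|\theta|\leq\norm{g}_{L^\infty}$ and $t^\kappa[\theta]_{C^\kappa}\leq C_B\norm{g}_{L^\infty}$. If the data converge weakly-$*$, and the drifts converge in distributions with uniform bounds, then the solutions converge locally uniformly in $\R^2\times(0,1]$.
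\end{lemma}

Given $A>0$, apply this with $B$ a suitable multiple of $A$, and set
\[
\cX=\{\vartheta\text{ odd}:\ |\vartheta|\leq2A,\ [\vartheta]_{C^\kappa}\leq2AC_B\}.
\]
This set is convex, and compact for the norm $\sup|\vartheta|/(1+|x|)$. Let $g$ be odd and $0$-homogeneous with $|g|\leq2A$. For $\vartheta\in\cX$, solve the linear equation with drift $(\vec R^\perp\vartheta)(x/t)$ and datum $g$. By uniqueness, the solution is odd and self-similar. Call its profile $T_g\vartheta$. Then $T_g\colon\cX\to\cX$ is jointly continuous in $(g,\vartheta)$. Its fixed points are smooth by~\cite[Lemmas~2.9 and~2.10]{AB}, so they are profiles of self-similar solutions.

If $g\geq0$ on $Q$, then $T_g\vartheta\geq0$ on $Q$. Indeed, by the continuity in Lemma~\ref{lem:AB}, it suffices to treat smooth bounded drifts with the same symmetry and odd data in $C^\infty_c$. Such a solution decays at infinity, and it cannot develop a negative minimum over $Q$, because $\Lambda$ of an odd function is negative at such a point.

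Now fix a fixed point with $|g|\leq A$, and let $\Theta(y)=A^{-1}\vartheta(Ay)$. Then $|\Theta|\leq1$, and~\eqref{eq:profile} holds with $\psi=G\Theta$. Put $U=\nabla^\perp\psi$. For a measurable function $f(\varphi)$ with values in $[0,1]$, the \emph{tracer} with datum $f$ is $\chi[f](y)=A^{-1}(T_{Af}\vartheta)(Ay)$. It is linear in $f$, and $\chi=\chi[f]$ satisfies
\[
V\cdot\nabla\chi+\nu\Lambda\chi=0,\qquad0\leq\chi\leq1\ \text{ on }Q .
\]
Its \emph{flux} is the $C^1$ vector field
\begin{equation}\label{eq:b}
b=\chi V-\nu\nabla G\chi,\qquad\text{which satisfies}\qquad\div b=-2\chi .
\end{equation}
Since $G\chi\geq0$ on $Q$, the flux through the walls is directed out of $Q$.

\section{Flux estimates}

From now on, $\e$ is small depending on $n$, and $\nu\leq\nu_0(\e)$. Put
\[
L=\log(1/\e),\qquad\lambda=e^{\sqrt L}.
\]
Thus $\lambda$ exceeds every power of $L$ and is smaller than every negative power of $\e$. We write $X\lea Y$ if $X\leq L^CY$ with an absolute constant $C$, and $X\approx Y$ if $X\lea Y\lea X$.

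A quantity is \emph{negligible}, written $\negl$, if it is $O(\e^N)$ for every $N$. We write $\negl(y)$ for a non-negative function with negligible integral over the region in question. For example, Lemma~\ref{lem:G}(v) gives, for $|u|\leq1$,
\begin{equation}\label{eq:JN}
\int_{Q_r}\big(|\nabla Gu|-L^2\big)_+\leq\negl\cdot r^2\qquad\text{for all }r>0 .
\end{equation}
Finitely many error bounds below tend to zero as $\nu\to0$ at fixed $\e$. We choose $\nu_0(\e)$ so that they are negligible. All estimates are uniform in the solution and in the tracer.

\subsection{Barriers}

For a domain $\Omega\subset Q$ with outer normal $\vec n$, and $\Gamma\subset\p\Omega$, set
\[
\Out(\Gamma)=\int_\Gamma(b\cdot\vec n)_+,\qquad\In(\Gamma)=\int_\Gamma(b\cdot\vec n)_- .
\]
We write $y\wedge dy=y_1\,dy_2-y_2\,dy_1$. This form vanishes along rays from the origin. The next lemma replaces the method of characteristics, which is unavailable because we have no useful bound on $\nabla V$.

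\begin{lemma}[Barriers]\label{lem:barrier}
Let $\Omega\subset Q$ be a piecewise smooth Jordan domain, contained in a ball whose radius depends only on $\e$. Let $\Gamma_0,\Gamma_1\subset\p\Omega$ be disjoint arcs. Suppose that
\begin{equation}\label{eq:barrierhyp}
\psi(q)-\psi(p)+\int_p^qy\wedge dy\leq-\e^6\qquad\text{for all }p\in\Gamma_0,\ q\in\Gamma_1,
\end{equation}
where the integral follows the positively oriented boundary. Then every tracer satisfies
\begin{equation}\label{eq:barrier}
\Out(\Gamma_1)\leq\In(\p\Omega\setminus\Gamma_0)+\negl .
\end{equation}
If $\Gamma_1$ and a piece of the walls enclose a region $K$ outside $\Omega$, then also
\begin{equation}\label{eq:barriermass}
2\int_K\chi\leq\In\big(\p\Omega\setminus(\Gamma_0\cup\Gamma_1)\big)+\negl .
\end{equation}
\end{lemma}

\begin{proof}
Let $X_t$ be the flow of $b$, and equip $\Gamma_1$ with the measure $d\mu=(b\cdot\vec n)_+\,ds$. Follow the trajectory through $q\in\Gamma_1$ backward until it first meets $\p\Omega$, at time $-T(q)$ and at the point $p(q)$. The map $(q,t)\mapsto X_{-t}q$, $0<t<T(q)$, is injective. Since $\div b\leq0$, its Jacobian is at least $b\cdot\vec n(q)$. Hence
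\begin{equation}\label{eq:occupation}
\int\!\!\int_0^{T(q)}k(X_{-t}q)\,dt\,d\mu(q)\leq\int_\Omega k\qquad\text{for all }k\geq0 .
\end{equation}
In particular, $T<\infty$ almost everywhere. By the area formula, the trajectories through corners or tangency points of $\p\Omega$ cover a null set, so they carry no $\mu$-measure. Along the remaining trajectories, the flux through a tube decreases in forward time. Therefore $\mu\{p(q)\notin\Gamma_0\}\leq\In(\p\Omega\setminus\Gamma_0)$.

Suppose that $p(q)\in\Gamma_0$. The trajectory $\gamma$ from $p$ to $q$ is a simple arc in $\Omega$. With the boundary arc in~\eqref{eq:barrierhyp}, it bounds a subdomain $\Omega'$. The form $\omega=d\psi+y\wedge dy$ has integral $2|\Omega'|\geq0$ around $\p\Omega'$, so $|\int_\gamma\omega|\geq\e^6$. On the other hand, $\omega(V)=0$ and $|\omega|=|V|$, whence $|\omega(b)|\leq\nu|V||\nabla G\chi|$. By~\eqref{eq:occupation} and Lemma~\ref{lem:G}(v),
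\[
\mu\{p(q)\in\Gamma_0\}\leq\nu\e^{-6}\int_\Omega|V||\nabla G\chi|\leq C(\e)\nu .
\]
This proves~\eqref{eq:barrier}. For~\eqref{eq:barriermass}, note that $2\int_K\chi\leq\Out(\Gamma_1)-\In(\Gamma_1)$ by~\eqref{eq:b}.
\end{proof}

\subsection{Flux through the walls}

Diffusion removes tracer at the walls. Since the drift is only controlled in $\mathrm{BMO}$, it takes an argument to see that this loss vanishes with $\nu$.

\begin{lemma}[No anomalous wall flux]\label{lem:wall}
For fixed $R\geq1$, we have $\int_{\p Q\cap B_R}b\cdot\vec n\to0$ as $\nu\to0$.
\end{lemma}

\begin{proof}
Constants may depend on $R$. We treat the wall $y_2=0$. The other is handled in the same way, with $\psi-y_1y_2$ in place of
\[
\Psi=\psi+y_1y_2,\qquad V=\nabla^\perp\Psi-2y_2e_2 .
\]

\emph{1. A good scale}. Let $\tilde\chi=\phi\chi$, where $\phi$ is a radial cutoff equal to $1$ on $B_{10R}$. Testing the tracer equation with $\phi^2\chi$ gives $\nu\norm{\tilde\chi}_{\dot H^{1/2}}^2\les1$. Write $\tilde\chi=u+v$, where $u$ is a radial mollification of $\tilde\chi$ at scale $\tau$. By Plancherel's theorem,
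\[
\int_0^\infty\big(\tau\norm{\nabla u}_{L^2}^2+\tau^{-1}\norm{v}_{L^2}^2\big)\frac{d\tau}\tau\les\nu^{-1}.
\]
So there is $\tau\in(\nu^4,\nu^3)$ such that, with $\delta=\tau/\nu\leq\nu^2$,
\begin{equation}\label{eq:goodscale}
\tau\norm{\nabla u}_{L^2}+\norm{v}_{L^2}\les\delta^{1/2}|\log\nu|^{-1/2}.
\end{equation}

\emph{2. A gradient bound}. Let $E=\{y\in Q:y_1<2R,\ y_2<2\delta,\ |\Psi|<2\tau\}$. We claim that
\begin{equation}\label{eq:E}
\int_E|\nabla\Psi|^2\les\delta .
\end{equation}
Cover $E$ by $O(1/\delta)$ squares $P$ of side $4\delta$ centered on the wall. By oddness, the mean of $\nabla\Psi$ on $P$ has the form $me_2$. The $\mathrm{BMO}$ bound gives $|m|\les|\log\delta|$ and $\int_P|\nabla\Psi-me_2|^2\les\delta^2$. By Hardy's inequality, $\int_P|\Psi/y_2-m|^2\les\delta^2$. At points of $E$ with $|m|y_2\geq4\tau$, we have $|m|\leq2|\Psi/y_2-m|$. Hence $m^2|E\cap P|\les\delta^2+|m|\tau\delta\les\delta^2$. Summing over $P$ gives~\eqref{eq:E}.

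\emph{3. The test function}. Let $\eta_0\geq0$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
\[
\eta=\eta_0(y_1/R)\,\eta_0(y_2/\delta),\qquad g=\eta\,\eta_0(\Psi/\tau),\qquad Z=\int_0^\Psi\eta_0(t/\tau)\,dt .
\]
By~\eqref{eq:b}, the flux in question is at most $\int b\cdot\nabla g$. By~\eqref{eq:E}, in $L^2(Q)$,
\[
\norm{g}+\tau\norm{\nabla g}\les\delta^{1/2},\qquad\norm{Z\nabla\eta}+\tau\norm{\nabla^\perp Z\cdot\nabla\eta}\les\tau\delta^{-1/2}.
\]
We have $V\cdot\nabla g=\nabla^\perp Z\cdot\nabla\eta-2y_2\p_2g$, and the last term has $L^1$ norm $O(\delta^2/\tau)=O(\nu)$. Moreover, $\nabla^\perp Z\cdot\nabla\eta=-\div(Z\nabla^\perp\eta)$, and $Z=0$ on the walls. Integrating by parts in the term containing $u$, and using~\eqref{eq:goodscale},
\[
\Big|\int\chi V\cdot\nabla g\Big|\les\delta^{-1/2}\big(\tau\norm{\nabla u}+\norm{v}\big)+\nu\to0 .
\]
For the diffusive part, write $\nabla G\chi=\vec Rv+\vec Ru+\nabla G(\chi-\tilde\chi)$. The last field is uniformly smooth near $\supp g$. Also $\norm{\vec Ru}_{L^\infty}\les|\log\tau|$ and $\norm{\div\vec Ru}\les\norm{\nabla u}$. Integrating the last two terms by parts,
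\[
\nu\Big|\int\nabla G\chi\cdot\nabla g\Big|\les\frac{\nu\delta^{1/2}}\tau\big(\norm{v}+\tau\norm{\nabla u}\big)+\nu|\log\tau|\to0 .\qedhere
\]
\end{proof}

\subsection{The far field}

For $g\in C_c^\infty(\R^2)$, let $g_r=g(\cdot/r)$ and $I(r)=r^{-2}\int\chi g_r$, where $\chi=\chi[f]$. The initial condition says that $I(\infty)=\int fg$. By~\eqref{eq:b},
\begin{equation}\label{eq:I}
-r^3I'(r)=\int(\chi U-\nu\nabla G\chi)\cdot\nabla g_r-\int_{\p Q}g_r\,b\cdot\vec n .
\end{equation}

\begin{lemma}[Mass]\label{lem:mass}
Suppose that $u=\chi[f]$ and $\int f\,d\varphi\leq\beta$, or that $u=1-\chi[f]$ and $\int(1-f)\,d\varphi\leq\beta$. Then $\int_{Q_r}u\lea(\beta+\negl)\,r^2$ for all $r\geq1$.
\end{lemma}

\begin{proof}
First take $g\in C_c^\infty(Q_1)$ with $0\leq g\leq1$ and $\int_{Q_1}(1-g)$ negligible. Then~\eqref{eq:I} and Lemma~\ref{lem:G}(v) give $|I(r)-I(\infty)|\leq C(\e)/r$. So $\int_{Q_r}u\leq(\beta+\negl)r^2$ for $r\geq R(\e)$.

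Next take a cutoff $g$ equal to $1$ on $B_1$ and supported in $B_2$, and define $I$ with $u$ in place of $\chi$. Since $\int U\cdot\nabla g_r=0$, in both cases~\eqref{eq:I}, \eqref{eq:JN} and Lemma~\ref{lem:wall} give
\[
|I'(r)|\les r^{-2}\big(L^2I(2r)+\negl\big),\qquad1\leq r\leq R(\e).
\]
Thus $I_*=\sup_{r\geq L^3}I(r)$ satisfies $I_*\les\beta+\negl+I_*/L$. This proves the bound for $r\geq L^3$, and smaller radii cost a factor $L^6$.
\end{proof}

\begin{lemma}[A far arc]\label{lem:far}
Let $\e^5\leq\beta\leq\e$, and suppose that $f=0$ on $(0,2\beta)$. There is a radius $R\geq10$, bounded in terms of $\e$, such that $\int|b|$ over the arc $\{|y|=R,\ \varphi\leq\beta\}$ is negligible.
\end{lemma}

\begin{proof}
Choose cutoffs $g_1,g_2,g_3\geq0$ supported in $\{y\neq0,\ |\varphi|<2\beta\}$, with $g_1=1$ on $\{1\leq|y|\leq2,\ |\varphi|\leq\beta\}$ and $g_{k+1}=1$ on $\supp g_k$. The corresponding functions $I_k$ vanish at infinity, and the wall term in~\eqref{eq:I} has a favorable sign. With constants depending on $\e$, we get $I_3(r)\les1/r$ and, by H\"older's inequality,
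\[
I_k(r)\les\int_r^\infty\big(I_{k+1}(t)^{9/10}+\nu\big)\,t^{-2}\,dt .
\]
Therefore $I_1(r)\les r^{-5/2}+\nu^{9/10}$ for $r\geq1$. For some $R\in(r,2r)$, the integral of $|b|$ over the arc is $\les r^2I_1(r)+rI_1(r)^{9/10}+\nu r$. Take $r$ large and then $\nu$ small.
\end{proof}

\section{The outer flow}

We now choose the datum. Define
\begin{equation}\label{eq:parameters}
\alpha_1=1,\qquad\alpha_{j+1}=\lambda^{-12}\alpha_j^4,\qquad\sigma_j=\lambda^3\alpha_j^{1/2},\qquad\rho_j=\alpha_j/\lambda,\qquad\varphi_j=\e^4\sigma_j .
\end{equation}
Only the indices $j\leq n+1$ are used. Note that $\sigma_{j+1}=\rho_j^2/\lambda$. Fix smooth functions $f_\pm\colon(0,\pi/2)\to[0,1]$ such that
\begin{itemize}
\item $f_+=1$ on $[2\e,\pi/2-2\e]$, and $f_+=0$ outside $(\e,\pi/2-\e)$;
\item $f_-=0$ outside $(\varphi_{n+1},2\varphi_1)$;
\item $f_-\leq\alpha_j$ on $(0,\varphi_j]$ and $f_-=\alpha_j$ on $[2\varphi_{j+1},\varphi_j]$, for $1\leq j\leq n$.
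\end{itemize}
The datum in Theorem~\ref{thm:main} is the odd extension of
\begin{equation}\label{eq:datum}
\theta_0=f_+(\varphi)-\e f_-(\varphi).
\end{equation}

We will need to deform $f_-$. Call $f$ \emph{admissible} if it is measurable, $0\leq f\leq1$, and $f=0$ for $\varphi>2\varphi_1$. In this section and the next, $\Theta$ comes from any fixed point with datum $A(f_+-\e f)$, where $f$ is admissible. Then
\[
\Theta=\chi_+-\e\chi,\qquad\chi_+=\chi[f_+],\qquad\chi=\chi[f].
\]
The natural size of $\psi$ is
\[
w(y)=\frac{y_1y_2}{\e+|y|},
\]
which is increasing in each variable.

\subsection{A lower bound for the stream function}

\begin{lemma}[Positive fluid reaches the scale $\e$]\label{lem:lower}
There are absolute constants $C$ and $C_0$ such that $\avg{\chi_+}_r\geq1/2$ for all $r\geq L^C\e$, and
\begin{equation}\label{eq:lower}
\psi\geq L^{-C_0}w\qquad\text{whenever }|y|\geq\lambda\e^2\text{ and }d\geq\e^6|y| .
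\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=1-\chi_+$. Lemma~\ref{lem:mass} gives $\int_{Q_r}\zeta\lea\e r^2$ for $r\geq1$. To reach smaller scales, let $R\in[\e,1]$ and
\[
\varrho=R+y_1+y_2,\qquad g=(y_2-y_1)\varrho^{-1+1/L}.
\]
On $Q_2$ we have $|g|\les1$, and both $\p_2g$ and $-\p_1g$ lie between $c/(L\varrho)$ and $C/\varrho$. Since $|\nabla^2g|\les\varrho^{-2}$ and $\varrho$ is affine,
\begin{equation}\label{eq:gLip}
|\nabla g(y)-\nabla g(z)|\les\frac{|y-z|}{\varrho(y)\varrho(z)} .
\end{equation}
Let $\eta$ be a cutoff equal to $1$ on $B_1$ and supported in $B_2$. Put $u=\eta\zeta$ and $X=X(R)=\int u/\varrho\les1$.

The field $\zeta V+\nu\nabla G\chi_+$ has divergence $-2\zeta$, and its wall flux is negligible by Lemma~\ref{lem:wall}. Test it with $\eta g$, and use~\eqref{eq:JN} and $|y||\nabla g|\les1$. This gives $\int u\,U\cdot\nabla g\lea\e$. Now decompose
\[
\psi=G1-Gu-G(\zeta-u)-\e G\chi .
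\]
On $Q_2$, the last two terms have gradient at most $CL^2(|y|+\e)+\negl(y)$, by Lemma~\ref{lem:G}(iv) and~\eqref{eq:JN}. Consequently,
\[
\int u\,\big(\p_2g\,\p_1-\p_1g\,\p_2\big)(G1-Gu)\lea\e .
\]
By Lemma~\ref{lem:images}(i) and $\p_1G1+\p_2G1\ges1$, the terms containing $G1$ and $J_iu$ add up to at least $cX/L$. By antisymmetry and~\eqref{eq:gLip}, the terms containing $D_iu$ are bounded by
\[
C\iint\frac{u(y)u(z)}{\varrho(y)\varrho(z)|y-z|}\,dy\,dz\les X^{3/2}\norm{u/\varrho}_{L^\infty}^{1/2}\leq X^{3/2}R^{-1/2}.
\]
We have shown that $X\lea\e+X^{3/2}R^{-1/2}$. Since $X$ is continuous in $R$ and $X(1)\lea\e$, it follows that $X(R)\lea\e$ for $L^C\e\leq R\leq1$. Thus $\int_{Q_R}\zeta\lea\e R$ in this range. Increasing $C$ proves the first claim.

Lemma~\ref{lem:G}(ii), with $r=|y|+L^C\e$, now gives $G\chi_+\gea w$. In the region of~\eqref{eq:lower} we have $\e G\chi\les\e Ld$ and $w\ges\lambda\e d$. This proves~\eqref{eq:lower}.
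\end{proof}

The lower bound provides barriers. Put $r_0=L^{-C_0-1}$. For $\e^5\leq\tau\leq\e$, let $\Sigma_\tau$ be the curve $\{w=\tau\}\cap[0,r_0]^2$, continued from its right endpoint to infinity along a ray from the origin. The angle of this ray is $O(\tau/r_0)$. The set $\{w\leq\tau\}\cap[0,r_0]^2$ is star-shaped and has area $O(\tau r_0)$. So the integral of $|y\wedge dy|$ is $O(\tau r_0)$ along $\Sigma_\tau$, and also along any segment in that set. By~\eqref{eq:lower}, every $p\in\Sigma_\tau$ with $|p|\geq\lambda\e^2$ satisfies
\begin{equation}\label{eq:side}
-\psi(p)+O(\tau r_0)\leq-\tfrac12L^{-C_0}\tau .
\end{equation}

\subsection{The empty core}

Positive fluid cannot cross $\Sigma_\tau$ on its way to the corner. In principle, it could still come back down the $y_2$-axis, against the main flow. We exclude this by an iteration.

\begin{lemma}[Positive fluid avoids smaller scales]\label{lem:core}
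For every $N$ there is $C_N$ such that $\int_{Q_r}\chi_+=O(\e^N)$ for $r=\e L^{-C_N}$.
\end{lemma}

\begin{proof}
Let $K(\tau,r)=\{w<\tau\}\cap(0,r)^2$ and $m(\tau,r)=\int_{K(\tau,r)}\chi_+$. Let $\tau=\e L^{-a}$ with a fixed $a\geq4C_0+10$, and let $r\leq r_0/4$ be a fixed multiple of $r_0$. Put $\tau'=L^{C_0+2}\sqrt{\e\tau}$. We claim that
\begin{equation}\label{eq:iteration}
m(\tau,r)\leq\e^c\,m(L\tau',4r)+\negl
\end{equation}
with an absolute $c>0$. One step replaces $a$ by $a/2-C_0-3$. Starting from a large $a$ and a small $r/r_0$, we may therefore iterate any fixed number of times. Since $Q_\tau\subset K(\tau,r)$, the lemma follows.

\emph{1. Reduction to the returning flux}. Let $K=K(\tau,r)$ and $r'\in(2r,3r)$. Let $\Omega$ be the domain outside $K$ bounded by the walls, the lid $\{y_2=r',\ w\leq\tau'\}$, the curve $\Sigma_{\tau'}$, and the far arc given by Lemma~\ref{lem:far} for $\chi_+$ and $\beta=\e/2$. (The ray of $\Sigma_{\tau'}$ has angle $O(\e/L^2)$.) Take $\Gamma_0=\Sigma_{\tau'}\cap\p\Omega$ and $\Gamma_1=\p K\cap Q$.

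On $\Gamma_1$ we have $d\les\sqrt{\e\tau}$, so $\psi\les L\sqrt{\e\tau}$ by Lemma~\ref{lem:G}(iii). Also $y\wedge dy\leq0$ along $\Gamma_1$, which is traversed clockwise. So~\eqref{eq:side} implies~\eqref{eq:barrierhyp}. Apply~\eqref{eq:barriermass} and average over $r'$:
\begin{equation}\label{eq:lid}
m(\tau,r)\leq\frac1r\int_Y(V_2)_-+\negl,\qquad Y=\{2r<y_2<3r,\ w<\tau'\}.
\end{equation}

\emph{2. Only nearby fluid can reverse the flow}. Let $K'=K(L\tau',4r)$ and $y\in Y$, so that $y_1\leq2\tau'$. If $z\notin K'$, then $|y-z|\ges Ly_1$. For such $z$, differentiating the second line of~\eqref{eq:G} gives
\[
\p_{y_1}G(y,z)\geq\frac{G(y,z)}{2y_1}\geq0 .
\]
Consider the set of $z$ with $\e^{1/3}\leq|y-z|\leq\e^{1/6}$ and $z_1\geq|y-z|/2$. It is disjoint from $K'$. The same formula shows that $G/y_1\ges|y-z|^{-2}$ there. Since $\int_{Q_2}(1-\chi_+)\lea\e$, we obtain $\p_1G(\chi_+\one_{Q\setminus K'})\ges L$ on $Y$. The remaining parts of $V_2=\p_1\psi-y_2$ are bounded by $|\nabla G(\chi_+\one_{K'})|+\e L^2+1+\negl(y)$. Hence
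\[
(V_2)_-\leq\big(|\nabla G(\chi_+\one_{K'})|-c_1L\big)_++\negl(y)\qquad\text{on }Y,
\]
with an absolute $c_1>0$. By Lemma~\ref{lem:G}(v), the integral of the first term is at most $c_1L\,(Cp/(c_1L))^p\,m(L\tau',4r)$. Choose $p=c_1L/(eC)$ and insert the result in~\eqref{eq:lid}. This proves~\eqref{eq:iteration}.
\end{proof}

\subsection{Reduction to the corner}

Define \emph{corner variables} by
\[
y=\e^2\hat y,\qquad\psi=\e^3\hat\psi,\qquad V=\e\hat V,\qquad b=\e\hat b .
\]
The values of tracers are unchanged. Dropping the hats, we have
\begin{equation}\label{eq:cornervariables}
V=\nabla^\perp\psi-\e y,\qquad\div b=-2\e\chi .
\end{equation}
Lemma~\ref{lem:barrier} applies with $\e\,y\wedge dy$ in place of $y\wedge dy$ and $\e^3$ in place of $\e^6$. For $1\leq j\leq n+1$, we introduce
\[
\chi_j=\chi[\one_{(\varphi_j,\pi/2)}],\qquad u_j=\chi[f\one_{(\varphi_j,\pi/2)}],\qquad t_j=\e\sigma_j\lambda^{-1/2}.
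\]

\begin{proposition}[The flow near the corner]\label{prop:corner}
In corner variables, there are $s\approx1$ and a box $\cB=(0,h)^2$, $\lambda\leq h\leq2\lambda$, with the following properties.
\begin{enumerate}
\item[(a)] $\int_\cB\chi_+$ is negligible. On $\overline\cB$, we have $\psi=sy_1y_2-G(\chi\one_\cB)+E$, where
\[
|E|\leq\lambda^{-1/2}y_1y_2+\negl,\qquad|\nabla E|\leq\lambda^{-1/2}|y|+\negl(y).
\]
\item[(b)] The inflow of $\chi$, $u_j$ and $\chi_j$ through the top of $\cB$ is negligible.
\item[(c)] The inflow of $\chi$ and $u_j$ through the right side of $\cB$ is $\lea\e\lambda^3$.
\item[(d)] The inflow of $\chi_j$ through the part of the right side where $y_1y_2\leq t_j$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue in the original variables. Let $r_1=\e^{5/4}$ and $\psi^\circ=G(\chi_+\one_{|y|>r_1})$. By Lemma~\ref{lem:core}, $\int_{Q_{r_1}}\chi_+$ is negligible. So $G\chi_+-\psi^\circ$ is negligible in $L^\infty$, and its gradient is negligible in $L^2$. Write $\psi^\circ=y_1y_2k(y)$ as in Lemma~\ref{lem:G}(iv), and let $S=k(0)$. Lemma~\ref{lem:lower} gives $S\gea1/\e$. Lemma~\ref{lem:core} with $N=4$ gives $S\lea1/\e$. Put $s=\e S$. On $Q_{\e^{7/4}}$,
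\begin{equation}\label{eq:strain}
|k-S|+|y||\nabla k|\leq\e^{1/5}S .
\end{equation}

It follows that, on $Q_{\e^{7/4}}$,
\[
-V_1\geq\tfrac12Sy_1-\e L^2-\negl(y),\qquad V_2\geq\tfrac12Sy_2-\e L^2-\negl(y).
\]
By Fubini's theorem, we can choose $H=\e^2h$ with $h\in[\lambda,2\lambda]$ such that the following holds for all the listed tracers. Within $Q_{\e^{7/4}}$, the flux to the right across $\{y_1=H\}$ and the flux downward across $\{y_2=H\}$ are negligible. This includes (b).

For (a), it remains to estimate $G(\chi\one_{Q\setminus\cB})$ in corner variables. Where $|y|<\lambda/2$, use Lemma~\ref{lem:G}(iv). Elsewhere in $\cB$, this function is at most $L^2d+\negl$ by Lemma~\ref{lem:G}(iii), and its gradient is at most $L^2+\negl(y)$. Both bounds suffice.

For (c), let $\tau=\lambda^3\e^3$ and $\Omega=\{H<y_1<r,\ 0<w<\tau\}$. By Lemma~\ref{lem:mass} and~\eqref{eq:JN}, we can choose $r\in(r_0/2,r_0)$ so that $\int|b|\lea\e^4\lambda^3$ over the right end of $\Omega$. The left end lies in $Q_{\e^{7/4}}$ and contains the right side $\Gamma_1$ of the box. On $\Gamma_1$ we have $\psi\lea\tau/\lambda$. Let $\Gamma_0$ be the upper boundary of $\Omega$. Then~\eqref{eq:side} implies~\eqref{eq:barrierhyp}, and~\eqref{eq:barrier} gives $\Out(\Gamma_1)\lea\e^4\lambda^3$. In corner variables, this is (c).

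For (d), let $\tau=\varphi_j\lambda^{-1/4}$. Let $\Omega$ be the region below $\Sigma_\tau$ between the line $\{y_1=H\}$ and the far arc for $\chi_j$, with $\beta=\varphi_j/2$. Let $\Gamma_1$ be the segment in (d), on which $\psi\lea\tau\lambda^{-1/4}$. Again take $\Gamma_0$ to be the upper boundary. Now the inflow through $\p\Omega\setminus\Gamma_0$ is negligible, so~\eqref{eq:barrier} gives (d).
\end{proof}

\section{Corner eddies}

Throughout this section we use corner variables. Let
\[
M=\int_{(0,\lambda)^2}\chi .
\]

We begin with the balance of first moments. Let $u$ be $\chi$ or $u_j$, and test~\eqref{eq:cornervariables} on $\cB$ with $y_2-y_1$. The inflow equals the outflow plus the absorption, and it is $\lea\e\lambda^3$ by Proposition~\ref{prop:corner}. Therefore
\begin{equation}\label{eq:moment}
\int_\cB u\,(\p_1\psi+\p_2\psi)\leq\e\lambda^5 .
\end{equation}
For $u=\chi$, Proposition~\ref{prop:corner}(a) and~\eqref{eq:JN} turn this into $\int_\cB\chi|y|\lea\int_\cB\chi+\e\lambda^5$. Since $|y|\geq\lambda$ outside $(0,\lambda)^2$, we conclude that
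\begin{equation}\label{eq:frame}
M\leq2\alpha_j\quad\Longrightarrow\quad\int_\cB\chi\leq5\alpha_j .
\end{equation}

\subsection{Which fluid feeds an eddy}

The next lemma says that a region of reversed flow attached to the walls is fed only by small labels. Put
\[
W_j=\{y\in\cB:\ y_1y_2<4\lambda^2\alpha_j^{1/2}\}.
\]
This set is star-shaped, $|W_j|\lea\sigma_j/\lambda$, and $W_1=\cB$.

\begin{lemma}[Feeding]\label{lem:feeding}
Suppose that $j=1$ or $M\leq2\alpha_j$. Let $K\subset\overline{W_j}$ be a closed piecewise smooth Jordan domain which meets $\p W_j$ in a single arc of the walls. Let $\gamma$ be the rest of $\p K$, oriented clockwise around $K$, and let $\gamma_q$ be the part of $\gamma$ preceding $q$. If
\begin{equation}\label{eq:feeding}
\psi(q)+\e\int_{\gamma_q}y\wedge dy\leq\tfrac14st_j\qquad\text{for all }q\in\gamma,
\end{equation}
then $\int_K\chi_j$ is negligible, uniformly in $K$.
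\end{lemma}

\begin{proof}
Take $\Omega=W_j\setminus K$ and $\Gamma_1=\gamma$. Let $\Gamma_0$ consist of the hyperbolic part of $\p W_j$, if there is one, and the part of its right side where $y_1y_2\geq t_j$.

On the hyperbola, $G(\chi\one_\cB)\les\alpha_j^{1/2}$ by~\eqref{eq:frame} and Lemma~\ref{lem:G}(i). On the rest of $\Gamma_0$, we have $G(\chi\one_\cB)\les Ly_1y_2/\lambda$ by Lemma~\ref{lem:G}(iii). Hence $\psi\geq st_j/2$ on $\Gamma_0$. Along $\p W_j$, the integral of $\e|y\wedge dy|$ is $2\e|W_j|\leq st_j/8$. So the expression in the barrier hypothesis is at most $-st_j/8$. Now apply~\eqref{eq:barriermass} and Proposition~\ref{prop:corner}(b),(d).
\end{proof}

\subsection{Small eddies cannot be sustained}

\begin{proposition}[First gap]\label{prop:gap1}
Let $2\leq j\leq n+1$, and suppose that $f\leq\alpha_j$ on $(0,\varphi_j)$. If $M\leq2\alpha_j$, then $M\leq\alpha_j/2$.
\end{proposition}

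\begin{proof}
Let $u=u_j\one_\cB$ and $v=(\chi-u_j)\one_\cB$. Then $0\leq v\leq\alpha_j$. By Lemma~\ref{lem:mass}, $\int v\lea\alpha_j\sigma_j\leq\alpha_j\lambda^{-3}$. So it suffices to show that $\int u=o(\alpha_j)$. By~\eqref{eq:frame}, we already have $\int u\leq5\alpha_j$.

Let $\eta=\e^{1/20}$, $u'=u\one_{\{d\geq\eta\}}$, and $F=Gu'/(y_1y_2)$. The main step is to prove that
\begin{equation}\label{eq:wallspeed}
F\leq\tfrac74s\qquad\text{on the walls}.
\end{equation}
Suppose that~\eqref{eq:wallspeed} fails at a point $y^*$. Let $O$ be the component of $\{y\in\overline Q:F>\frac32s\}$ containing $y^*$.

\emph{1. The flow is reversed near $O$}. Lemma~\ref{lem:G}(i) gives $Gu'\les Ld$ and $Gu'\les\alpha_j^{1/2}$. So wherever $F\geq s$, we have
\begin{equation}\label{eq:inside}
|y|\leq\lambda/2,\qquad y_1y_2\leq\lambda\alpha_j^{1/2}.
\end{equation}
Tile $\overline Q$ by closed squares of side $\ell=\eta^6$, and let $\mathcal P$ be the family of squares meeting $O$. Where $d\leq\eta/2$ and $|y|\leq\lambda$, formula~\eqref{eq:G} gives $|\nabla F|\les\lambda^3\eta^{-5}$. Where $d\geq\eta/4$, we use instead that $Gu'$ is bounded in $C^{9/10}$, by Lemma~\ref{lem:G}(v) and Morrey's inequality. In both cases $F$ oscillates by $O(\lambda^3\eta)$ on a square. Thus, on every square of $\mathcal P$, we have $F\geq\frac54s$ and hence~\eqref{eq:inside}. Since $u'\leq\chi\one_\cB$, Proposition~\ref{prop:corner}(a) also gives
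\begin{equation}\label{eq:negative}
\psi\leq-\tfrac15sy_1y_2+\negl\qquad\text{on }\textstyle\bigcup\mathcal P .
\end{equation}

\emph{2. The tracer $u'$ is negligible in $O$}. Let $P\in\mathcal P$ be a square not touching the walls. The set $O$ is connected, relatively open, and reaches a wall. So there is a chain of squares in $\mathcal P$, with consecutive squares sharing a side, from a wall to $P$. Take a shortest such chain. Only its first square touches a wall. Form a simple polygonal path by dropping a perpendicular from the first center to that wall and joining consecutive centers. Let $K$ be the union of $P$ and the closed $\ell/4$-neighborhood of the path in $\overline Q$, taken in the maximum norm. Then $K\subset\bigcup\mathcal P$, and by~\eqref{eq:inside} it has the shape required in Lemma~\ref{lem:feeding}.

We check~\eqref{eq:feeding}. The curve $\gamma$ has length $O(\lambda^2/\ell)$. If $d(q)\geq\ell/4$, then~\eqref{eq:negative} bounds the left side by $-cs\ell^2+C\e\lambda^3/\ell$, which is negative. Otherwise $q$ lies on the first or last edge of $\gamma$, within $\ell/4$ of an endpoint. Since $\int_\gamma y\wedge dy=-2|K|\leq0$, the left side is then at most $C\e\lambda\ell$, which is less than $st_j/4$.

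As $u'\leq\chi_j$, Lemma~\ref{lem:feeding} shows that $\int_Pu'$ is negligible. There are $O(\lambda^2\ell^{-2})$ squares, and $u'=0$ on those touching a wall. So $\int_Ou'$ is negligible.

\emph{3. The maximum principle}. By Lemma~\ref{lem:G}(i), the continuous function
\[
G(u'\one_{Q\setminus O})-\tfrac32sy_1y_2
\]
is subharmonic in the bounded set $O\cap Q$. It is non-positive on the boundary, hence non-positive inside. The contribution of $u'\one_O$ to $F(y^*)$ is $O(\lambda^2\eta^{-5})\int_Ou'$, by~\eqref{eq:G}. Thus $F(y^*)\leq\frac32s+\negl$, a contradiction. This proves~\eqref{eq:wallspeed}.

\emph{4. The moment balance}. By the antisymmetry of $D_1$ and $D_2$, Lemma~\ref{lem:images}(ii), and~\eqref{eq:wallspeed},
\[
\int u'\,(\p_1+\p_2)Gu'=\int u'\,(J_1u'+J_2u')\leq\tfrac78s\int u\,(y_1+y_2).
\]
Since $\nabla G$ is bounded on $L^2$, replacing $u'$ by $u$ on the left costs $O((\lambda\eta)^{1/2})$. Also $|\nabla Gv|\leq L^2\alpha_j+\negl(y)$. Inserting these bounds and Proposition~\ref{prop:corner}(a) into~\eqref{eq:moment} gives
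\[
\frac s{10}\int u\,(y_1+y_2)\les L^2\alpha_j^2+\e^{1/50}\les L^2\alpha_j^2 .
\]
Because $0\leq u\leq1$, we have $\int u\,(y_1+y_2)\ges(\int u)^{3/2}$. Hence $\int u\lea\alpha_j^{4/3}=o(\alpha_j)$.
\end{proof}

\subsection{Large eddies sustain themselves}

\begin{proposition}[Second gap]\label{prop:gap2}
Let $1\leq j\leq n$. Suppose that $f=\alpha_j$ on $(2\varphi_{j+1},\varphi_j)$, and that $j=1$ or $M\leq2\alpha_j$.
\begin{enumerate}
\item[(i)] If $\avg{\chi}_{\rho_j}\geq\alpha_j/4$, then $\avg{\chi}_{\rho_j}\geq3\alpha_j/4$.
\item[(ii)] If $f=\alpha_j$ on all of $(0,\varphi_j)$, then $\avg{\chi}_{\rho_j}\geq3\alpha_j/4$ without further assumption.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho\leq\rho_j$, and suppose that $\avg{\chi}_\rho\geq\alpha_j/4$. Lemma~\ref{lem:G}(ii) gives $G(\chi\one_\cB)\ges\lambda y_1y_2$ on $Q_{2\rho}$, so $\psi\leq\negl$ there. Apply Lemma~\ref{lem:feeding} with $K=\overline{Q_{2\rho}}$, noting that $y\wedge dy\leq0$ along $\gamma$. We obtain
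\begin{equation}\label{eq:doubling}
\avg{\chi}_\rho\geq\alpha_j/4\quad\Longrightarrow\quad\int_{Q_{2\rho}}\chi_j\leq\negl ,
\end{equation}
uniformly in $\rho\leq\rho_j$. By comparison of the data,
\begin{equation}\label{eq:compare}
\chi\geq\alpha_j(1-\zeta-\chi_j),\qquad\zeta=1-\chi[\one_{(2\varphi_{j+1},\pi/2)}].
\end{equation}
Lemma~\ref{lem:mass} gives $\int_\cB\zeta\lea\sigma_{j+1}=\rho_j^2/\lambda$. Together with~\eqref{eq:doubling} for $\rho=\rho_j$, this proves (i).

In case (ii), inequality~\eqref{eq:compare} holds with $\zeta=1-\chi[1]$, whose integral over $\cB$ is negligible. Choose $\rho=2^{-k}\rho_j\in[\e,2\e]$. On $Q_\rho$ we have $\psi\lea\e^2$, which is less than $st_j/4$. So Lemma~\ref{lem:feeding} applies directly to $\overline{Q_\rho}$, and~\eqref{eq:compare} gives $\avg{\chi}_\rho\geq3\alpha_j/4$. By~\eqref{eq:doubling} and~\eqref{eq:compare}, this inequality passes from $\rho$ to $2\rho$. After $k$ steps we reach $\rho_j$.
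\end{proof}

\section{Counting solutions}

We use the fixed point index $i(T,\cU)$ of a continuous map $T\colon\cX\to\cX$ on a relatively open set $\cU$ whose boundary contains no fixed point; see~\cite[Section~11]{Am}. It is additive over disjoint open subsets which together contain all fixed points in $\cU$. It is invariant under homotopies without fixed points on $\p\cU$, and $i(T,\cX)=1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\e$ small, let $\theta_0$ be given by~\eqref{eq:datum}, and let $A\geq A_0=1/\nu_0(\e)$. For admissible $f$, write $T^f=T_{A(f_+-\e f)}$. Put $T=T^{f_-}$.

\emph{1. Multiplicity}. For $\vartheta\in\cX$, let $\chi_\vartheta(y)=-(A\e)^{-1}\vartheta(A\e^2y)$. If $\vartheta$ is a fixed point of $T^f$, then $\chi_\vartheta-\chi$ is negligible in $L^1(\cB)$, by Proposition~\ref{prop:corner}(a). Define open subsets of $\cX$ by $\cV_1=\cX$ and
\begin{align*}
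\cV_j&=\Big\{\vartheta\in\cX:\int_{(0,\lambda)^2}|\chi_\vartheta|<\alpha_j\Big\},&&2\leq j\leq n+1,\\
\cU_j&=\big\{\vartheta\in\cV_j:\avg{\chi_\vartheta}_{\rho_j}>\alpha_j/2\big\},&&1\leq j\leq n .
\end{align*}
On $\cU_j$ we have $\int_{Q_{\rho_j}}|\chi_\vartheta|\ges\alpha_j\rho_j^2$, which is much larger than $\alpha_{j+1}$. So $\cU_j$ and $\cV_{j+1}$ are disjoint subsets of $\cV_j$.

Let $j\geq2$, and deform $f_-$ linearly to $0$. The bound $f\leq\alpha_j$ on $(0,\varphi_j)$ is preserved, so Proposition~\ref{prop:gap1} keeps all fixed points off $\p\cV_j$. When $f=0$, all fixed points lie in $\cV_j$. Hence
\[
i(T,\cV_j)=1,\qquad1\leq j\leq n+1 .
\]

Next let $j\leq n$, and deform $f_-$ linearly to $\alpha_j\one_{(0,\varphi_j)}$. Along this path, $f\leq\alpha_j$ on $(0,\varphi_j)$ and $f=\alpha_j$ on $(2\varphi_{j+1},\varphi_j)$. So Propositions~\ref{prop:gap1} and~\ref{prop:gap2}(i) keep all fixed points off $\p\cU_j$. At the end of the path, every fixed point lies in $\cV_j$: for $j\geq2$, Lemma~\ref{lem:mass} gives $M\lea\alpha_j\sigma_j=o(\alpha_j)$. By Proposition~\ref{prop:gap2}(ii), it then lies in $\cU_j$. Hence
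\[
i(T,\cU_j)=1,\qquad1\leq j\leq n .
\]

Thus $T$ has a fixed point in each of $\cU_1,\dots,\cU_n,\cV_{n+1}$. Moreover, $i(T,\cV_j)\neq i(T,\cU_j)+i(T,\cV_{j+1})$, so there is another in $\cV_j\setminus(\cU_j\cup\cV_{j+1})$ for each $j\leq n$. These $2n+1$ sets are disjoint.

\emph{2. Persistence}. Since $\cX$ is compact, $T_g\to T$ uniformly on $\cX$ as $g\to A\theta_0$ in $L^\infty$. So all the indices above are unchanged for $g$ close to $A\theta_0$.

\emph{3. Bifurcation}. Use the set $\cX$ belonging to $A_0$, and consider the compact set
\[
\mathcal S=\{(A,\vartheta)\in[0,A_0]\times\cX:\ T_{A\theta_0}\vartheta=\vartheta\}.
\]
Suppose that the projection $(A,\vartheta)\mapsto A$ is injective near each point of $\mathcal S$. Then its fibers are finite. Surround the points of one fiber by small disjoint open subsets of $\cX$. For nearby $A$, these sets contain all fixed points, each contains at most one, and their indices are unchanged. So the number of fixed points with non-zero index is constant on $[0,A_0]$. This number is $1$ at $A=0$ and at least $2$ at $A=A_0$, a contradiction.

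Therefore local injectivity fails at some $(A_*,\vartheta_*)\in\mathcal S$, which gives the two required sequences. Finally, $A_*>0$, since solutions with datum $A\theta_0$ are unique for small $A$ by~\cite[Theorem~1.2]{AB}.
\end{proof}

\end{document}
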